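\documentclass[reqno, oneside, 12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Kloosterman sums in the Selberg range]{Half-integral weight Kloosterman sums in the Selberg range, and a hybrid sub-Weyl bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the half-integral weight Kloosterman sums $S(n,n,c,\nu)$ cancel, with a power saving, when summed over $c\le X$ with $X$ as small as $n^{1/4+\ep}$. The spectral estimates need $X>n^{8/9}$, and $X>n^{2/3}$ even under the Lindel\"of hypothesis. As an application we pass the Weyl exponent of Conrey--Iwaniec and Young in a hybrid range. There is an absolute $\delta>0$ such that $L(\frac12,f\otimes\chi_D)\ll (k|D|)^{1/3-\delta}$ for every Hecke cusp form $f$ of level one and weight $2k$ and every fundamental discriminant $D$ with $k^{2-\delta}\le |D|\le k^{2+\delta}$. The main tool is a bound for bilinear forms with Kloosterman fractions whose numerator is an arbitrary power of the lengths.
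\end{abstract}
\maketitle

\section{Introduction}

Let $\nu$ be a multiplier system on $\Gamma_0(N)$ and write $e(x)=e^{2\pi ix}$. Define $\alpha_\nu\in[0,1)$ by $\nu\begin{psmallmatrix}1&1\\0&1\end{psmallmatrix}=e(-\alpha_\nu)$, and put $\tilde n=n-\alpha_\nu$. For $N\mid c$, the Kloosterman sums attached to $\nu$ are
\[
S(m,n,c,\nu)=\sum_{\substack{0\le a,d<c\\ \gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}\in\Gamma_0(N)}}\overline\nu(\gamma)\,e\Big(\frac{\tilde ma+\tilde nd}{c}\Big).
\]
The Linnik--Selberg problem asks for cancellation in $\sum_{c\le X}S(m,n,c,\nu)/c$, uniformly in $m$ and $n$. For the usual multipliers, Weil's bound gives $X^{1/2}|\tilde m\tilde nX|^\ep$.

For the trivial multiplier, Kuznetsov \cite{Ku} obtained the exponent $\frac16$ in $X$, and Sarnak and Tsimerman \cite{ST} made his estimate uniform. In half-integral weight, Ahlgren and Andersen \cite{AA} treated the eta multiplier. Sun \cite{S1,S2} treated a large class of multipliers, with an error term whose basic shape is $X^{1/6}+|\tilde m\tilde n|^{143/588}$. For the Kloosterman sums of Kohnen's plus space, Andersen and Duke \cite[Theorem~1.3]{AD} proved the bound
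\begin{equation}\label{AD}
\big(X^{1/6}+(dd')^{2/9}(uw)^{1/3}\big)(mnX)^\ep ,
\end{equation}
where $m=|d|u^2$, $n=|d'|w^2$, and $d,d'$ are fundamental discriminants of the same sign, not both $1$. The Lindel\"of hypothesis would replace $\frac29$ by $\frac16$.

These results come from the spectral theory of automorphic forms, which weakens quickly in the \emph{Selberg range} $X<|\tilde m\tilde n|^{1/2}$. Consider the diagonal $m=n=|d|$, which governs the size of Fourier coefficients. There \eqref{AD} improves on Weil's bound only for $X>n^{8/9}$, and under the Lindel\"of hypothesis only for $X>n^{2/3}$. We use a different method to reach $X>n^{1/4+\ep}$ unconditionally. This is enough to prove a sub-Weyl bound for central $L$-values (Theorem~\ref{thmWeyl}).

We need two definitions. Let $\nu_\theta$ and $\nu_\eta$ be the multipliers of the theta function and of Dedekind's eta function.

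\begin{definition}
A multiplier on $\Gamma_0(N)$ is of \emph{Sali\'e type} if it equals $\psi\nu_\theta^{\pm1}$ (with $4\mid N$) or $\psi\nu_\eta^{\pm1}$, where $\psi$ is a Dirichlet character modulo $N$ evaluated at the lower right entry.
\end{definition}

This class contains the multipliers shown to be admissible in \cite[Lemma~1.2]{S2}.

\begin{definition}
Given $X\ge2$, a real function on an interval $I$ is \emph{$(R,K)$-regular} if it extends holomorphically to the set of complex numbers at distance less than $R$ from $I$, and is bounded there by $X^K$.
\end{definition}

\begin{theorem}\label{thmMain}
For every $0<\ep\le\frac14$ there is $\delta>0$ with the following property. Let $\nu$ be of Sali\'e type on $\Gamma_0(N)$. Suppose that $24\tilde m=tu^2$ and $24\tilde n=tw^2$ with $t$ square-free and $u,w$ positive integers, and that
\[
X\ge\max\big(2,\ |t|^{1/4+\ep},\ (\tilde m\tilde n)^\ep\big).
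\]
\begin{enumerate}
\item[(i)] If $X\le(\tilde m\tilde n)^{1/2-\ep}$, then
\[
\sum_{N\mid c\le X}\frac{S(m,n,c,\nu)}{c}\ll_{N,\ep}X^{1/2-\delta}.
\]
\item[(ii)] If $|t|\ge X^\ep$, then for every interval $I\subset[1,X]$ and every $(X^{1-\delta},1/\ep)$-regular function $F$ on $I$,
\[
\sum_{N\mid c\in I}\frac{S(m,n,c,\nu)}{c}\,e(F(c))\ll_{N,\ep}X^{1/2-\delta}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Three comments may be helpful.
\begin{itemize}
\item The hypothesis on $m,n$ says that $\tilde m\tilde n$ is a nonzero rational square. It holds whenever $\tilde m=\tilde n\ne0$, and then (i) covers $|n|^{1/4+\ep}\le X\le|n|^{1-\ep}$.
\item When $t$ is bounded, $X$ may be an arbitrarily small power of $\tilde m\tilde n$.
\item Take $\nu=\nu_\theta$, $N=4$ and $m=n=p^2$. The main term attached to the eigenvalue $\frac3{16}$ in \cite[Theorem~1.3 and Conjecture~1.4]{S2} is then a nonzero constant, independent of $p$, times $X^{1/2}$. By (i) there is no such term for $p^\ep\le X\le p^{2-\ep}$. Those statements therefore need a modified main term in this case. We do not use them.
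\end{itemize}
\end{remark}

As in Iwaniec's paper \cite{Iw}, Sali\'e's formula turns these sums into bilinear forms with Kloosterman fractions. Our new input is the following estimate. Here $a\sim A$ means $A<a\le2A$, and $\bar a$ is the inverse of $a$ modulo the denominator.

\begin{theorem}\label{thmBil}
For every $K\ge1$ there is $\delta>0$ with the following property. Let $X\ge2$ and $X^{1/K}\le A,B\le X$, and let $h$ be an integer with $1\le|h|\le X^K$. Let $F$ be $(ABX^{-\delta},K)$-regular on an interval $I$. If $|\alpha_a|,|\beta_b|\le1$, then
\[
\sum_{\substack{a\sim A,\ b\sim B\\ (a,b)=1,\ ab\in I}}\alpha_a\beta_b\,e\Big(\frac{h\bar a}{b}+F(ab)\Big)\ll_K ABX^{-\delta}.
\]
\end{theorem}

The difficult case is $A\asymp B$. For $F=0$, the first power saving there is due to Duke, Friedlander and Iwaniec \cite{DFI2}. It was improved by Bettin and Chandee \cite{BC}, by Dong, Robles and Zeindler \cite{DRZ}, and by Pascadi \cite{Pa}, who saves $A^{1/12-\ep}$ for $|h|\ll A^{4/3}$. Their savings are far larger than ours, but they decay as $h$ grows. For example, the bound of \cite{BC} is nontrivial only for $|h|<A^{21/10}$. The application below needs $h\approx A^4$, together with a phase $F$ of size about $A^2$.

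The idea of the proof is this. After Cauchy's inequality we meet a product of four shifted Kloosterman fractions. On each line $b+\lambda a=\text{const}$, each of them is periodic up to a smooth phase, with a period slightly longer than the line. For all but a power-small proportion of the points $(a,b)$, there are many slopes $\lambda$ for which all four periods have a prime factor of a convenient size. On those lines Heath-Brown's $q$-analogue of van der Corput's method \cite{HB1,HB2} applies, and the same differencing removes the smooth phase.

\subsection{Application}
Let $H_{2k}$ be the set of normalized Hecke eigenforms in the space of cusp forms of weight $2k$ on $\mathrm{SL}_2(\Z)$. Let $D$ be a fundamental discriminant, with quadratic character $\chi_D$. By the formula of Kohnen and Zagier \cite{KZ}, the value $L(\frac12,f\otimes\chi_D)$ is essentially the square of a Fourier coefficient of weight $k+\frac12$. The analytic conductor is $\asymp(k|D|)^2$. Extending the work of Conrey and Iwaniec \cite{CI}, Young \cite{Yo} proved the hybrid Weyl bound
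\begin{equation}\label{Young}
L(\tfrac12,f\otimes\chi_D)\ll_\ep(k|D|)^{1/3+\ep};
\end{equation}
see \cite[Appendix~A]{AD} for even $D$. We go below this exponent, with no condition on the factorization of $D$.

\begin{theorem}\label{thmWeyl}
There is an absolute constant $\delta>0$ such that for every $f\in H_{2k}$ and every fundamental discriminant $D$ with $k^{3/2}\le|D|\le k^3$,
\[
L(\tfrac12,f\otimes\chi_D)\ll\big(k+|D|^{1/2}\big)k^{-5\delta}.
\]
In particular,
\[
L(\tfrac12,f\otimes\chi_D)\ll(k|D|)^{1/3-\delta}\qquad\text{for }k^{2-\delta}\le|D|\le k^{2+\delta}.
\]
\end{theorem}

To our knowledge, \eqref{Young} had not been improved by a power for prime $|D|$ in any range of $k$ and $D$.

We also evaluate the first moment in a single weight. Put
\[
\omega_f=\frac{\Gamma(2k-1)}{(4\pi)^{2k-1}\langle f,f\rangle}=\frac{2\pi^2}{(2k-1)L(1,\mathrm{sym}^2f)}.
\]

\begin{theorem}\label{thmMoment}
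There is an absolute constant $\delta>0$ such that for every fundamental discriminant $D$ with $(-1)^kD>0$ and $k^{3/2}\le|D|\le k^3$,
\[
\sum_{f\in H_{2k}}\omega_fL(\tfrac12,f\otimes\chi_D)=2+O\big(|D|^{1/2}k^{-1-\delta}\big).
\]
\end{theorem}

Weil's bound gives the error $|D|^{1/2}k^{-1+\ep}$, and hence an asymptotic formula for $|D|\le k^{2-\ep}$. Theorem~\ref{thmMoment} carries the asymptotic beyond $k^2$.

Our constants $\delta$ are effective but very small, and we have not computed them. We do not improve \eqref{Young} for fixed $k$, nor the term $X^{1/6}$ in \eqref{AD}.

Section~2 collects the formulas that we need. Theorem~\ref{thmBil} is proved in Section~3. Section~4 treats the character sums that arise when one of $a,b$ is very small, and Section~5 combines the two estimates to prove Theorem~\ref{thmMain}. The results on $L$-values are deduced in Section~6.

\section{Background}

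We always assume that $X$ and $k$ are large. A function is \emph{$1$-bounded} if its absolute value is at most $1$. We interpret $e(h\bar n/s)$ as $0$ when $(n,s)>1$. For coprime positive integers $a,b$ we have the reciprocity law
\begin{equation}\label{recip}
\frac{\bar a}{b}+\frac{\bar b}{a}\equiv\frac1{ab}\pmod1.
\end{equation}
Cauchy's estimates for Taylor coefficients give the following fact.

\begin{lemma}\label{Taylor}
Let $F$ be $(R,K)$-regular on $I$ and let $\kappa>0$. On each subinterval of $I$ of length at most $RX^{-\kappa}$, the function $F$ differs by $O(X^{-1})$ from a real polynomial of degree at most $\lceil(K+1)/\kappa\rceil$.
\end{lemma}

\subsection{Kloosterman sums}
Let $\gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}$ with $c,d>0$. Then $\nu_\theta(\gamma)=(\frac cd)\epsilon_d^{-1}$, where $\epsilon_d$ is $1$ or $i$ according as $d\equiv1$ or $3\pmod4$. By Knopp's formula (see \cite[\S2]{S2}), $\nu_\eta(\gamma)$ is the product of two factors. One is $(\frac dc)$ for odd $c$ and $(\frac cd)$ for even $c$. The other is a root of unity depending only on $\gamma$ modulo $24$.

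In the notation of Theorem~\ref{thmMain}, let $t^*$ be the odd part of $|t|$, and put
\[
v=|t|uw=24\sqrt{\tilde m\tilde n},\qquad P=6Nv,\qquad\chi=\Big(\frac{\cdot}{t^*}\Big).
\]

\begin{lemma}\label{Salie}
Let $N\mid c_0\mid P^\infty$ and $q=24c_0$. There is a $1$-bounded function $\omega$ of period $q$ such that, for every positive integer $c_1$ coprime to $P$,
\[
\frac{S(m,n,c_0c_1,\nu)}{c_0c_1}=\frac{\omega(c_1)\chi(c_1)}{\sqrt{c_1}}\sum_{\substack{ab=c_1\\(a,b)=1}}\Psi(a,b),\qquad
\Psi(a,b)=e\Big(\frac{2v\,\overline{qa}}{b}-\frac{2v\,\overline{qb}}{a}\Big).
\]
\end{lemma}

\begin{proof}
Put $c=c_0c_1$. The summand of $S(m,n,c,\nu)$ has period $c$ in $a$ and in $d$. We may therefore sum over $0<a,d\le24c=qc_1$ with $ad\equiv1\pmod c$, and divide by $24^2$.

Since $c_1b=(ad-1)/c_0$, the matrix $\gamma$ is determined modulo $24$ by $a,d,c_1$ modulo $q$. By the formulas above and quadratic reciprocity, $\overline\nu(\gamma)$ is $(\frac d{c_1})$ times a $1$-bounded function of $a,d,c_1$ modulo $q$. The Chinese remainder theorem now gives
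\[
S(m,n,c,\nu)=\omega_0(c_1)\sum_{d\bmod c_1}\Big(\frac d{c_1}\Big)e\Big(\frac{\bar q\,(tu^2\bar d+tw^2d)}{c_1}\Big).
\]
Here $\omega_0$ has period $q$. Also $|\omega_0|\le c_0$, because there are $24^2\varphi(c_0)$ pairs $a,d$ modulo $q$ with $ad\equiv1\pmod{c_0}$.

By Sali\'e's formula \cite[Lemma~12.4]{IK}, the sum over $d$ equals
\[
\epsilon_{c_1}\sqrt{c_1}\,\Big(\frac{qt}{c_1}\Big)\sum_{y^2\equiv v^2\ (\mathrm{mod}\ c_1)}e\Big(\frac{2\bar qy}{c_1}\Big).
\]
The roots $y$ correspond to the coprime factorizations $c_1=ab$, through $y\equiv v\pmod b$ and $y\equiv-v\pmod a$. The term of such a root is $\Psi(a,b)$. Finally, since $8\mid q$, the factor $\epsilon_{c_1}(\frac{qt}{c_1})$ is $\chi(c_1)$ times a function of period $q$.
\end{proof}

For $\nu=\nu_\theta^{\pm1}$ we have the Weil bound $S(m,n,c,\nu)\ll\tau(c)(m,n,c)^{1/2}c^{1/2}$ \cite[Lemma~6.1]{DFI3}, where $\tau$ is the divisor function. Summing over the possible values of $(m,c)$, we get for $m\ge1$
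\begin{equation}\label{Weil}
\sum_{\substack{Y\le c\le Y+H\\4\mid c}}\frac{|S(m,n,c,\nu)|}{c}\ll_\ep\Big(\frac H{\sqrt Y}+1\Big)(mY)^\ep\qquad(0<H\le Y).
\end{equation}

\subsection{Holomorphic cusp forms of half-integral weight}
Let $(-1)^kD>0$ and $\mu=k-\frac12$. Each $f\in H_{2k}$ corresponds to a Hecke eigenform $g=\sum a_g(n)e(nz)$ in Kohnen's plus space of weight $k+\frac12$ on $\Gamma_0(4)$. We normalize it by $\int_{\Gamma_0(4)\backslash\HH}|g|^2y^{k+1/2}\,y^{-2}dx\,dy=1$. These forms are an orthonormal basis of the plus space.

For positive $m,n$ with $(-1)^km,(-1)^kn\equiv0,1\pmod4$, the Petersson formula of \cite[Proposition~4]{Ko} reads
\[
\frac{\Gamma(\mu)}{(4\pi\sqrt{mn})^{\mu}}\sum_g\overline{a_g(m)}a_g(n)=\frac23\Big(\delta_{m,n}+2\pi\,e\big(-\tfrac{2k+1}8\big)\mathcal K(m,n)\Big),
\]
where
\begin{equation}\label{Kdef}
\mathcal K(m,n)=\Big(2\sum_{4\mid c}-\sum_{8\mid c}\Big)\frac{S(m,n,c,\nu_\theta^{2k+1})}{c}\,J_\mu\Big(\frac{4\pi\sqrt{mn}}{c}\Big).
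\end{equation}
Note that $\nu_\theta^{2k+1}=\nu_\theta^{\pm1}$.

Let $\lambda_f$ denote the Hecke eigenvalues of $f$, normalized so that $|\lambda_f(p)|\le2$. Let $b_f$ be the multiplicative function given by
\[
b_f(p^j)=\lambda_f(p^j)-\chi_D(p)p^{-1/2}\lambda_f(p^{j-1})\qquad(j\ge1).
\]
In our normalization, the main formula of \cite{KZ} and the Shimura relation are
\[
\frac{\Gamma(\mu)}{(4\pi|D|)^\mu}|a_g(|D|)|^2=\frac13\,\omega_fL(\tfrac12,f\otimes\chi_D),\qquad
a_g(|D|\ell^2)=a_g(|D|)\,\ell^{\mu}\,b_f(\ell).
\]
In particular $L(\frac12,f\otimes\chi_D)\ge0$, and
\begin{equation}\label{trace}
\sum_{f\in H_{2k}}\omega_fL(\tfrac12,f\otimes\chi_D)\,b_f(\ell_1)b_f(\ell_2)=2\delta_{\ell_1,\ell_2}+O\big(|\mathcal K(|D|\ell_1^2,|D|\ell_2^2)|\big).
\end{equation}

\subsection{Bessel functions}
Put $\xi(y)=y^{-1}\sqrt{1-y^2}-\arccos y$. This function is holomorphic for $0<|y|<1$. The uniform asymptotic expansions in \cite[\S\S10.19--10.20]{DLMF} give
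\begin{equation}\label{J1}
J_\mu(\mu/y)\ll(y/\mu)^{1/2}\big(|1-y|+\mu^{-2/3}\big)^{-1/4}\qquad(0<y\le2).
\end{equation}
For $0<y\le1-\mu^{-2/3}$ they also give
\begin{equation}\label{J2}
J_\mu(\mu/y)=\Big(\frac{2y}{\pi\mu}\Big)^{1/2}(1-y^2)^{-1/4}\Big(\cos\big(\mu\xi(y)-\tfrac\pi4\big)+O\big(\mu^{-1}(1-y)^{-3/2}\big)\Big).
\end{equation}
On the other side of the turning point, \cite[(10.14.5)]{DLMF} implies
\begin{equation}\label{J3}
J_\mu(\mu/y)\ll y^{-1}\mu^{-10}\qquad(y\ge1+\mu^{-1/2}).
\end{equation}

\section{Bilinear forms with Kloosterman fractions}

In this section the implied constants depend only on $K$.

\subsection{A sum in one variable}
We first show that a Kloosterman fraction does not correlate with a smooth phase multiplied by periodic functions of coprime periods. Each period must be shorter than the sum, but their product may be much longer.

\begin{lemma}\label{oneDim}
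For every $K\ge1$ there is $\delta>0$ with the following property. Let $R\le X$, let $s$ be square-free with $X^{1/K}\le s\le RX^{-1/K}$, and let $(h,s)=1$. Let $g_1,\dots,g_7$ be $1$-bounded functions on $\Z$, with periods $q_i\le RX^{-1/K}$ coprime to $s$. If $f$ is $(R,K)$-regular on an interval $J$, then
\[
\sum_{n\in J}e\Big(\frac{h\bar n}{s}+f(n)\Big)g_1(n)\cdots g_7(n)\ll(|J|+R)X^{-\delta}.
\]
\end{lemma}

\begin{proof}
Put $\kappa=1/(4K)$, $H=\lfloor X^\kappa\rfloor$, $R_1=RX^{-\kappa}$ and $r=\lceil(K+1)/\kappa\rceil\ge8$. By Lemma~\ref{Taylor}, it suffices to bound the sum $\Sigma$ by $R_1X^{-\delta}$ when $|J|\le R_1$ and $f$ is a real polynomial of degree at most $r$. Set $g_i=1$ and $q_i=1$ for $7<i\le r$. Then $Hq_i\le R_1$ for all $i$.

Suppose that $\phi$ is supported on an interval of length at most $R_1$, and that $g$ is $1$-bounded with period $q\le R_1/H$. We have
\[
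\sum_ng(n)\phi(n)=\sum_ng(n)\frac1H\sum_{1\le j\le H}\phi(n+jq),
\]
so Cauchy's inequality gives
\begin{equation}\label{vdC}
\Big|\frac1{R_1}\sum_ng(n)\phi(n)\Big|^2\ll\frac1H\sum_{|j|<H}\Big|\frac1{R_1}\sum_n\phi(n+jq)\overline{\phi(n)}\Big|.
\end{equation}

We apply \eqref{vdC} with $q=q_1,\dots,q_r$ in turn. The $i$-th step removes the factor of period $q_i$. It replaces each later factor by a $1$-bounded function of the same period. After $r$ steps the polynomial has become constant. For $E\subset\{1,\dots,r\}$ put $\ell_E=\sum_{i\in E}j_iq_i$. We obtain
\begin{equation}\label{differenced}
\Big|\frac\Sigma{R_1}\Big|^{2^r}\ll\frac1{H^r}\sum_{|j_1|,\dots,|j_r|<H}\Big|\frac1{R_1}\sum_{n\in J(\mathbf j)}e\Big(\frac hs\sum_E(-1)^{r-|E|}\,\overline{n+\ell_E}\Big)\Big|.
\end{equation}
Here $J(\mathbf j)$ is a subinterval of $J$, and $n$ is restricted so that every $n+\ell_E$ is coprime to $s$.

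The summand has period $s$, and its mean over a period is a product of means modulo the primes $p\mid s$. Suppose that $p$ divides no $\ell_E$ with $E\ne\emptyset$. Then the rational function in the exponent has a simple pole at $0$ modulo $p$. By Weil's bound \cite{Bo}, the mean modulo $p$ is $O(p^{-1/2})$. We bound the other local means by $1$. The expression inside the absolute value in \eqref{differenced} is therefore
\[
\ll\frac s{R_1}+X^{o(1)}s^{-1/2}\prod_{E\ne\emptyset}(s,\ell_E)^{1/2}.
\]
This is $O(X^{-\kappa})$ unless $(s,\ell_E)>X^{\kappa2^{-r}}$ for some $E\ne\emptyset$.

To count the exceptions, fix $E$, an index $i\in E$, and a divisor $d>X^{\kappa2^{-r}}$ of $s$. Since $(q_i,d)=1$, the condition $d\mid\ell_E$ determines $j_i$ modulo $d$ in terms of the other variables. The proportion of exceptional $\mathbf j$ is thus $\ll\tau(s)(X^{-\kappa2^{-r}}+H^{-1})$. Hence the right side of \eqref{differenced} is at most $X^{-\kappa2^{-r}+o(1)}$.
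\end{proof}

\subsection{Proof of Theorem~\ref{thmBil}}
Let $\Sigma$ be the sum in the theorem, and put $\kappa=1/(200K)$. We may assume that $I\subset[AB,4AB]$. We will take $\delta\le\kappa/2$, so $F$ is regular with radius $ABX^{-\kappa/2}$.

By \eqref{recip}, we can replace $h\bar a/b$ by $-h\bar b/a$ if we add $h/z$ to $F(z)$. After renaming, we may therefore assume that $A\le B$, that $|F|\le2X^K$, and that
\[
\Sigma=\sum_{a,b}\alpha_a\beta_b\,\Phi(a,b),\qquad\Phi(a,b)=e\Big(\frac{h\bar b}{a}+F(ab)\Big).
\]
Here $\Phi(a,b)$ is taken to be $0$ unless $a\sim A$, $b\sim B$, $(a,b)=1$ and $ab\in I$. We use Lemma~\ref{oneDim} with $1000K$ in place of $K$, and write $\delta'$ for the saving it provides.

\subsubsection{The case $B\ge AX^\kappa$}
By Cauchy's inequality,
\[
|\Sigma|^2\ll B\sum_{a,a'\sim A}\Big|\sum_b\Phi(a,b)\overline{\Phi(a',b)}\Big|.
\]
Let $s$ be the product of the primes $p\,\|\,a$ with $p\nmid ha'$. If $s<A^{1/2}$, then $a$ has a divisor larger than $A^{1/4}$ which is either square-full or a divisor of $ha'$. For each $a'$ there are $O(A^{7/8})$ such $a$, and we bound their contribution trivially.

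Now let $s\ge A^{1/2}$. As a function of $b$, the summand is the product of four factors:
\begin{itemize}
\item $e(h'\bar b/s)$, for some $h'$ coprime to $s$;
\item two $1$-bounded functions, whose periods $a/s$ and $a'$ are coprime to $s$;
\item $e(F(ab)-F(a'b))$, whose phase is regular with radius $R=\frac12BX^{-\kappa/2}$.
\end{itemize}
All the periods are at most $2A\le4RX^{-\kappa/2}$. By Lemma~\ref{oneDim}, the sum over $b$ is $O(BX^{-\delta'})$. Thus $|\Sigma|^2\ll(AB)^2(A^{-1/8}+X^{-\delta'})$, as required.

\subsubsection{The case $A\le B<AX^\kappa$}
Put $H=\lceil X^\kappa\rceil$, and let $\mathcal R$ be the set of integer points in $(A/2,2A]\times(B/2,2B]$. Shifting the variables gives
\[
\Sigma=\sum_{(a,b)\in\mathcal R}\frac1{H^2}\sum_{1\le x,y\le H}\alpha_{a+x}\beta_{b+y}\Phi(a+x,b+y).
\]
We apply H\"older's inequality in $(a,b)$, and then Cauchy's inequality in $x$ and in $y$ to remove the coefficients. This yields
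\[
|\Sigma|^4\ll\frac{(AB)^3}{H^4}\sum_{1\le x,x',y,y'\le H}\Big|\sum_{(a,b)\in\mathcal R}G(a,b)\Big|,
\]
where
\[
G(a,b)=\Phi(a+x,b+y)\,\overline{\Phi(a+x',b+y)}\ \overline{\Phi(a+x,b+y')}\,\Phi(a+x',b+y').
\]
The terms with $x=x'$ or $y=y'$ contribute $O((AB)^4/H)$. For the others, denote the four distinct shifts by $(x_i,y_i)$, $1\le i\le4$, in the order displayed. It is enough to prove that
\begin{equation}\label{corr}
\sum_{(a,b)\in\mathcal R}G(a,b)\ll AB\big(X^{-\delta'}+H^{-1/2}(\log X)^4\big).
\end{equation}

\emph{Step 1: choosing the slopes.} For each integer $\lambda\in(H,2H]$ put
\[
\sigma_{i,\lambda}=\sigma_{i,\lambda}(a,b)=b+y_i+\lambda(a+x_i).
\]
On $\mathcal R$ we have $0<\sigma_{i,\lambda}\ll HA$. Since $\lambda>H$, we also have
\begin{equation}\label{distinct}
0<|\sigma_{i,\lambda}-\sigma_{1,\lambda}|\le3H^2\qquad(i=2,3,4).
\end{equation}
Let $\mathcal P_i$ be the set of primes in $(2^iH^4,2^{i+1}H^4]$ which do not divide $h$. These four sets are disjoint, and the condition $p\nmid h$ removes only $O(1)$ primes. Define
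\[
Z_\lambda(a,b)=\prod_{i=1}^4\#\{p\in\mathcal P_i:\ p\,\|\,\sigma_{i,\lambda}\},\qquad
z=\prod_{i=1}^4\sum_{p\in\mathcal P_i}\frac1p\Big(1-\frac1p\Big).
\]
Then $Z_\lambda\ll1$ and $z\asymp(\log X)^{-4}$.

Let $\lambda\ne\lambda'$ and $p_i,p_i'\in\mathcal P_i$. We claim that the eight congruence conditions $p_i\,\|\,\sigma_{i,\lambda}$ and $p_i'\,\|\,\sigma_{i,\lambda'}$ on $(a,b)$ are independent. For distinct primes this follows from the Chinese remainder theorem. If $p_i=p_i'$, then $(a,b)\mapsto(\sigma_{i,\lambda},\sigma_{i,\lambda'})$ is a bijection modulo $p_i^2$, because $p_i\nmid\lambda-\lambda'$. This proves the claim.

The modulus of the eight conditions is $\ll H^{64}\ll A^{1/3}$. So the mean of $Z_\lambda Z_{\lambda'}$ over $\mathcal R$ is $z^2(1+O(A^{-2/3}))$. In the same way the mean of $Z_\lambda$ is $z(1+O(A^{-2/3}))$. Expanding the square, as in Tur\'an's method, we find
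\[
\sum_{(a,b)\in\mathcal R}\Big(\frac1H\sum_\lambda Z_\lambda(a,b)-z\Big)^2\ll\frac{AB}H.
\]
By Cauchy's inequality,
\begin{equation}\label{insert}
\sum_{\mathcal R}G=\frac1{zH}\sum_\lambda\sum_{\mathcal R}GZ_\lambda+O\big(ABH^{-1/2}(\log X)^4\big).
\end{equation}

\emph{Step 2: summing along lines.} Fix $\lambda$ and primes $p_i\in\mathcal P_i$. The numbers $\sigma_i=\sigma_{i,\lambda}$ are constant on each line $b+\lambda a=\sigma$. The four conditions $p_i\,\|\,\sigma_i$ are congruence conditions on $\sigma$ to a modulus smaller than $A$. They hold for $O(HA/(p_1p_2p_3p_4))$ of the lines which meet $\mathcal R$.

Take one such line and parametrize it by $n=a+x_1$. Write $a_i=a+x_i$ and $b_i=b+y_i$. Since $b_i\equiv\sigma_i\pmod{a_i}$, we have $(a_i,b_i)=(a_i,\sigma_i)$, and \eqref{recip} gives
\begin{equation}\label{online}
\Phi(a_i,b_i)=e\Big(-\frac{h\,\overline{a_i}}{\sigma_i}\Big)\,e\Big(\frac h{a_i\sigma_i}+F(a_ib_i)\Big).
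\end{equation}
The conditions $a_i\sim A$, $b_i\sim B$ and $a_ib_i\in I$ confine $n$ to $O(1)$ intervals, each of length at most $B/H$.

Put $R=A/H^2\le B/H$. If $n$ moves by a complex number of size at most $R$, then $a_ib_i$ moves by $O(HAR)=O(AB/H)$. So the smooth phases in \eqref{online} add up to an $(R,K+1)$-regular function on each of these intervals.

Since $p_i\,\|\,\sigma_i$, the first factor in \eqref{online} is a product of two $1$-bounded functions of $n$, with periods $p_i$ and $\sigma_i/p_i$. Both periods are $\ll A/H^3=R/H$. Thus $G$ has eight periodic factors on the line. The one of period $p_1$ is $e(h'\bar n/p_1)$ with $p_1\nmid h'$. The other seven have periods coprime to $p_1$, by \eqref{distinct} and because $p_1\,\|\,\sigma_1$.

Lemma~\ref{oneDim} with $s=p_1$ now bounds the sum of $G$ over the line by $O(BH^{-1}X^{-\delta'})$. Summing over the lines and the primes, we get
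\[
\sum_{\mathcal R}GZ_\lambda\ll\sum_{p_1,\dots,p_4}\frac{HA}{p_1p_2p_3p_4}\cdot\frac BHX^{-\delta'}\ll zABX^{-\delta'}.
\]
With \eqref{insert} this gives \eqref{corr}, and Theorem~\ref{thmBil} follows. \qed

\section{Bounds on mixed character sums}

The next lemma is the Burgess bound \cite{Bu} with a polynomial phase. Sharper forms are known; see Heath-Brown and Pierce \cite{HBP} for prime moduli and Kerr \cite{Ke} for square-free moduli. We include a short proof of the form that we use.

\begin{lemma}\label{Burgess}
For $0<\ep\le\frac14$ and $r\ge1$ there is $\delta>0$ with the following property. Let $t$ be positive, odd and square-free, and put $H=t^{1/4+\ep}$. If $J$ is an interval of length at most $H$ and $f$ is a real polynomial of degree at most $r$, then
\[
\sum_{n\in J}\Big(\frac nt\Big)e(f(n))\ll_{\ep,r}Ht^{-\delta}.
\]
\end{lemma}

\begin{proof}
Let $w$ be a large integer depending on $\ep$ and $r$, and assume that $t$ is large. Put $V=\lceil t^{1/(2w)}\rceil$ and $U=\lfloor Ht^{-\ep/2}/V\rfloor$. We shift $n$ by $uv$ and average over $1\le v\le V$ and $1\le u\le U$ with $(u,t)=1$. The sum is then
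\[
\ll Ht^{-\ep/2}+\frac{t^{o(1)}}{UV}\sum_{x\bmod t}\varrho(x)\max_g\Big|\sum_{v\le V}\Big(\frac{x+v}t\Big)e(g(v))\Big|.
\]
Here $\varrho(x)$ counts the pairs $(n,u)$ with $n\equiv ux\pmod t$, and $g$ runs over the real polynomials of degree at most $r$ with $g(0)=0$.

Clearly $\sum\varrho(x)\ll UH$. For fixed $u_1,u_2$, the congruence $u_2n_1\equiv u_1n_2\pmod t$ has $O(H(u_1,u_2)/\max(u_1,u_2))$ solutions in $J^2$, because $UH\le t$. Hence $\sum\varrho(x)^2\ll UHt^{o(1)}$.

Round the coefficients of $g$ to multiples of $V^{-r-1}$. This changes the inner sum by $O(1)$, at a total cost of $Ht^{o(1)}/V$. It leaves $V^{r(r+1)}$ polynomials modulo $1$. For each of them,
\begin{align*}
\sum_{x\bmod t}\Big|\sum_{v\le V}\Big(\frac{x+v}t\Big)e(g(v))\Big|^{2w}
&\le\sum_{v_1,\dots,v_{2w}\le V}\Big|\sum_{x\bmod t}\Big(\frac{(x+v_1)\cdots(x+v_{2w})}t\Big)\Big|\\
&\ll V^{2w}t^{1/2+o(1)}.
\end{align*}
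Indeed, if some $v_j$ differs from all the others, then Weil's bound shows that the complete sum is at most $t^{1/2+o(1)}\prod_{i\ne j}(t,v_i-v_j)^{1/2}$. The remaining $O(V^w)$ tuples contribute $O(V^wt)$, and $V^w\ge t^{1/2}$.

By H\"older's inequality, the original sum is
\[
\ll Ht^{-\ep/2}+Ht^{o(1)}\Big(\frac1V+\Big(\frac{V^{r(r+1)}t^{1/2}}{UH}\Big)^{1/(2w)}\Big).
\]
Since $UH\asymp t^{1/2+3\ep/2}/V$, the last fraction is $O(t^{-\ep})$ when $w$ is large enough.
\end{proof}

When the modulus is small, the cancellation comes from the phase instead.

\begin{lemma}\label{Corput}
For $0<\ep\le\frac14$ there is $\delta>0$ such that
\[
\sum_{b\in J}e\Big(\frac Yb+\vartheta b\Big)\ll_\ep X^{1-\delta}
\]
for every interval $J\subset[X^{1/2},X]$, every $\vartheta\in\R$, and every real $Y$ with $X^{1+\ep}\le|Y|\le X^{1/\ep}$.
\end{lemma}

\begin{proof}
On a dyadic range $b\sim B$, the $j$-th derivative of the phase has size $\asymp_jTB^{-j}$ for $j\ge2$. Here $T=|Y|/B$ lies in $[X^\ep,X^{1/\ep}]$. We apply van der Corput's $j$-th derivative test \cite[Theorems~5.9 and~5.13]{Ti}. If $T\le B^{3/2}$, take $j=2$; this gives $T^{1/2}+BT^{-1/2}$. Otherwise take $j\ge3$ with $B^{-3/2}<TB^{-j}\le B^{-1/2}$. Then $j\ll_\ep1$, and the test saves a power of $B$ depending only on $j$.
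\end{proof}

\section{Proof of Theorem~\ref{thmMain}}

We treat both parts together, taking $I=[1,X]$ and $F=0$ in part (i). We will choose $\eta_1\le\ep/10$ and then $\eta\le\eta_1/2$, both depending only on $\ep$, and set $\delta=\eta/3$. The implied constants depend on $N$ and $\ep$.

Write $c=c_0c_1$ with $c_0\mid P^\infty$ and $(c_1,P)=1$, and apply Lemma~\ref{Salie}. Since $v\le24X^{1/(2\ep)}$, there are $X^{o(1)}$ values of $c_0\le X$. The terms with $c_1\le X^{1-\eta}$ therefore contribute $X^{(1-\eta)/2+o(1)}$.

In the other terms $c_0\le X^\eta$. By partial summation, it suffices to prove that
\begin{equation}\label{W}
W=\sum_{\substack{ab\in I'\\(a,b)=(ab,P)=1}}\omega(ab)\chi(ab)\Psi(a,b)\,e(F(c_0ab))\ll X^{1-\eta}
\end{equation}
for each such $c_0$ and each interval $I'\subset(X^{1-\eta},X]$ with $c_0I'\subset I$.

\subsection{The terms with $\min(a,b)\le X^{\eta_1}$}
The variables $a$ and $b$ cannot both be this small. Exchanging them only changes the sign of $v$, so we fix $a\le X^{\eta_1}$. By \eqref{recip},
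\[
\Psi(a,b)=e\Big(\frac Yb\Big)\,e\Big(-\frac{2v\bar b}{qa}-\frac{2v\,\overline{qb}}a\Big),\qquad Y=\frac{2v}{qa}.
\]
The last factor and $\omega(ab)$ have period $qa$ in $b$. We expand their product in additive characters. We do the same for the indicator function of $(b,P)=1$, whose Fourier coefficients have total size at most $\tau(P)$. The sum over $b$ is then at most $qaX^{o(1)}\max_\vartheta|T(\vartheta)|$, where
\[
T(\vartheta)=\sum_{b:\ ab\in I'}\chi(b)\,e\Big(\frac Yb+F(c_0ab)+\vartheta b\Big),\qquad0\le\vartheta<1.
\]
We claim that $T(\vartheta)\ll X^{1-\delta_1}$, where $\delta_1>0$ depends on $\ep$ but not on $\eta$ or $\eta_1$. Let $\delta_2$ be the saving in Lemma~\ref{Corput}, and put $\eta_2=\frac12\min(\delta_2,\ep)$.

Suppose first that $t^*\ge X^{\eta_2}$. This always holds in part (ii). The phase in $T(\vartheta)$ is $(X^{1-\ep/2},2/\ep)$-regular, because $\delta+\eta+\eta_1<\ep/2$. Cut the range of $b$ into intervals of length
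\[
(t^*)^{1/4+\ep/2}\le X^{(1/4+\ep/2)/(1/4+\ep)}\le X^{1-\ep}.
\]
On each of them, Lemma~\ref{Taylor} replaces the phase by a polynomial of degree $O_\ep(1)$. Lemma~\ref{Burgess} then saves a fixed power of $t^*$, and hence of $X$.

Suppose next that $t^*<X^{\eta_2}$. Then we are in part (i), so $F=0$ and $v\ge X^{1+2\ep}$. It follows that $X^{1+\ep}\le Y\le X^{1/\ep}$. Expanding $\chi$ in additive characters and applying Lemma~\ref{Corput}, we get $T(\vartheta)\ll t^*X^{1-\delta_2}\le X^{1-\delta_2/2}$. This proves the claim.

Now choose $\eta_1=\min(\delta_1/4,\ep/10)$. These terms contribute at most $X^{1+\eta+2\eta_1-\delta_1+o(1)}\ll X^{1-\eta}$ to $W$.

\subsection{The terms with $a,b>X^{\eta_1}$}
We split them into $O((\log X)^2)$ boxes $a\sim A$, $b\sim B$, with $A,B\ge X^{\eta_1}$ and $qAB\le24X$. The integers $q,a,b$ are pairwise coprime, so
\[
\frac{\overline{qa}}b+\frac{\overline{qb}}a+\frac{\overline{ab}}q\equiv\frac1{qab}\pmod1.
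\]
Put $a'=qa$ and $F_1(y)=F(y/24)-2v/y$. Then
\[
\Psi(a,b)\,e(F(c_0ab))=e\Big(\frac{2v\,\overline{ab}}q\Big)\,e\Big(\frac{4v\,\overline{a'}}b+F_1(a'b)\Big).
\]
Fix the class of $b$ modulo $q$. The factor $\omega(ab)e(2v\,\overline{ab}/q)$ then depends only on $a$. The factor $\chi(ab)$ and the condition $(ab,P)=1$ split between $a$ and $b$. So we have a sum as in Theorem~\ref{thmBil}, with $h=4v$ and lengths $qA$ and $B$, both in $[X^{\eta_1},X]$.

Take $K=1/\eta_1$, and let $\delta_3$ be the corresponding constant in that theorem. Choose $\eta=\min(\delta_3/3,\eta_1/2)$. The function $F_1$ is $(X^{1-\eta},K)$-regular on $qI'$, and $X^{1-\eta}\ge qABX^{-\delta_3}$. Hence Theorem~\ref{thmBil} applies. Summing over the classes and the boxes, we get a contribution
\[
\ll q(\log X)^2X^{1-\delta_3}\ll X^{1-\eta}.
\]
This proves \eqref{W} and completes the proof of Theorem~\ref{thmMain}. \qed

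\section{Proof of Theorem~\ref{thmWeyl} and Theorem~\ref{thmMoment}}

Both results follow from the next estimate for the sum $\mathcal K$ in \eqref{Kdef}. It saves a power of $k$ over Weil's bound.

\begin{proposition}\label{offdiag}
There is an absolute constant $0<\delta_0<1$ such that
\[
\mathcal K(|D|\ell_1^2,|D|\ell_2^2)\ll(|D|\ell_1\ell_2)^{1/2}k^{-1-\delta_0}
\]
whenever $D$ is fundamental, $k^{3/2}\le|D|\le k^3$ and $1\le\ell_1,\ell_2\le k$.
\end{proposition}

We deduce the theorems first.

\begin{proof}[Proof of Theorem~\ref{thmMoment}]
Take $\ell_1=\ell_2=1$ in \eqref{trace} and in Proposition~\ref{offdiag}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmWeyl}]
If $(-1)^kD<0$, the central value vanishes by the functional equation. Otherwise we use the amplifier of Duke, Friedlander and Iwaniec \cite{DFI1}.

Fix $f_0\in H_{2k}$. The Hecke relation gives $b_{f_0}(p^2)=\lambda_{f_0}(p)b_{f_0}(p)-1$. Since $|\lambda_{f_0}(p)|\le2$, each prime $p$ has an $\ell_p\in\{p,p^2\}$ with $|b_{f_0}(\ell_p)|\ge\frac13$. Let $x_p$ be the sign of $b_{f_0}(\ell_p)$. Put $Q=k^{\delta_0/3}$ and
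\[
\mathcal A_f=\frac1{\pi(Q)}\sum_{p\le Q}x_p\,b_f(\ell_p),
\]
so that $\mathcal A_{f_0}\ge\frac13$. By positivity, \eqref{trace} and Proposition~\ref{offdiag},
\[
\omega_{f_0}L(\tfrac12,f_0\otimes\chi_D)\le9\sum_{f\in H_{2k}}\omega_fL(\tfrac12,f\otimes\chi_D)\mathcal A_f^2\ll\frac1{\pi(Q)}+Q^2|D|^{1/2}k^{-1-\delta_0}.
\]
The standard bound $L(1,\mathrm{sym}^2f_0)\ll_\ep k^\ep$ gives $\omega_{f_0}\gg_\ep k^{-1-\ep}$. Therefore
\[
L(\tfrac12,f_0\otimes\chi_D)\ll\big(k+|D|^{1/2}\big)k^{-\delta_0/4}.
\]
This is the first assertion, with $\delta=\delta_0/20$.

If $k^{2-\delta}\le|D|\le k^{2+\delta}$, then $k+|D|^{1/2}\le2(k|D|)^{1/3}k^{\delta/3}$ and $k|D|\le k^4$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{offdiag}]
Put $m=|D|\ell_1^2$, $n=|D|\ell_2^2$ and $X=4\pi\sqrt{mn}/\mu$. The Bessel function in \eqref{Kdef} is $J_\mu(\mu/y)$ with $y=c/X$. Our goal is to save a power of $k$ over
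\[
\mathcal T=(X/k)^{1/2}\asymp(|D|\ell_1\ell_2)^{1/2}k^{-1}.
\]
We have
\[
k^{1/2}\le|D|^{1/3}\le X\ll k^4,\qquad mn\le k^{10}.
\]
The common square-free part $t$ of $24m$ and $24n$ satisfies $t\asymp|D|$. So Theorem~\ref{thmMain}(ii) applies with $\ep=\frac1{30}$, both for $N=4$ and for $N=8$. Let $\delta\le\frac1{100}$ be an admissible saving there, and put $\rho=X^{-\delta/2}$. Then $k^{-1/50}\ll\rho\le k^{-\delta/4}$. We split each of the two sums in \eqref{Kdef} into four ranges.

\emph{The range $y\le\rho$.} By \eqref{J1} and \eqref{Weil}, it contributes at most $\rho\,\mathcal Tk^{o(1)}$.

\emph{The range $y\ge1+\rho$.} By \eqref{J3} and \eqref{Weil}, it contributes $O(\mathcal Tk^{-9})$.

\emph{The range $|y-1|<\rho$.} We cut it into $O(\log k)$ pieces, on each of which $|y-1|+k^{-2/3}\asymp\rho'$ for some $k^{-2/3}\le\rho'\ll\rho$. By \eqref{J1} and \eqref{Weil}, such a piece contributes at most
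\[
k^{-1/2+o(1)}(\rho')^{-1/4}\big(\rho'X^{1/2}+1\big)\ll\big(\rho^{3/4}+k^{-1/12}\big)\mathcal Tk^{o(1)}.
\]
In the last step we used $\mathcal T\ge k^{-1/4}$.

\emph{The range $\rho<y\le1-\rho$.} Here we insert \eqref{J2}. By \eqref{Weil}, its error term contributes at most $\rho^{-7/4}\mathcal Tk^{-1+o(1)}$. In the main term, the amplitude is monotonic in $c$ and is $O(k^{-1/2}\rho^{-1/4})$. The cosine is a combination of the two functions $e(\pm F(c))$, where
\[
F(c)=\frac\mu{2\pi}\,\xi\Big(\frac cX\Big).
\]
Within distance $\rho X/2$ of the interval $[\rho X,(1-\rho)X]$, the function $F$ is holomorphic and $O(k/\rho)$. It is therefore $(X^{1-\delta},30)$-regular on that interval. By Theorem~\ref{thmMain}(ii) and partial summation, the main term contributes
\[
\ll k^{-1/2}\rho^{-1/4}X^{1/2-\delta}=\rho^{7/4}\mathcal T.
\]

Adding the four ranges gives $\mathcal K(m,n)\ll\rho^{3/4}\mathcal Tk^{o(1)}$. The proposition follows with $\delta_0=\delta/6$.
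\end{proof}

\begin{thebibliography}{DLMF}

\bibitem[AA]{AA} S. Ahlgren and N. Andersen, \emph{Kloosterman sums and Maass cusp forms of half integral weight for the modular group}, Int. Math. Res. Not. (2018), 492--570.

\bibitem[AD]{AD} N. Andersen and W. Duke, \emph{Modular invariants for real quadratic fields and Kloosterman sums}, Algebra Number Theory 14 (2020), 1537--1575.

\bibitem[BC]{BC} S. Bettin and V. Chandee, \emph{Trilinear forms with Kloosterman fractions}, Adv. Math. 328 (2018), 1234--1262.

\bibitem[Bo]{Bo} E. Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. 88 (1966), 71--105.

\bibitem[Bu]{Bu} D. A. Burgess, \emph{On character sums and $L$-series}, Proc. London Math. Soc. (3) 12 (1962), 193--206.

\bibitem[CI]{CI} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. 151 (2000), 1175--1216.

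\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

\bibitem[DRZ]{DRZ} A. Dong, N. Robles and D. Zeindler, \emph{Bilinear forms with Kloosterman fractions and applications}, arXiv:2601.00292.

\bibitem[DFI1]{DFI1} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions. II}, Invent. Math. 115 (1994), 219--239.

\bibitem[DFI2]{DFI2} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bilinear forms with Kloosterman fractions}, Invent. Math. 128 (1997), 23--43.

\bibitem[DFI3]{DFI3} W. Duke, J. Friedlander and H. Iwaniec, \emph{Weyl sums for quadratic roots}, Int. Math. Res. Not. (2012), 2493--2549.

\bibitem[HB1]{HB1} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978), 149--170.

\bibitem[HB2]{HB2} D. R. Heath-Brown, \emph{The largest prime factor of $X^3+2$}, Proc. London Math. Soc. (3) 82 (2001), 554--596.

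\bibitem[HBP]{HBP} D. R. Heath-Brown and L. B. Pierce, \emph{Burgess bounds for short mixed character sums}, J. London Math. Soc. (2) 91 (2015), 693--708.

\bibitem[Iw]{Iw} H. Iwaniec, \emph{Fourier coefficients of modular forms of half-integral weight}, Invent. Math. 87 (1987), 385--401.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[Ke]{Ke} B. Kerr, \emph{Some mixed character sums}, arXiv:1410.3587.

\bibitem[Ko]{Ko} W. Kohnen, \emph{Fourier coefficients of modular forms of half-integral weight}, Math. Ann. 271 (1985), 237--268.

\bibitem[KZ]{KZ} W. Kohnen and D. Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. 64 (1981), 175--198.

\bibitem[Ku]{Ku} N. V. Kuznetsov, \emph{The Petersson conjecture for cusp forms of weight zero and the Linnik conjecture. Sums of Kloosterman sums}, Mat. Sb. 111 (1980), 334--383.

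\bibitem[Pa]{Pa} A. Pascadi, \emph{Sums of Kloosterman fractions and applications}, arXiv:2611.34917.

\bibitem[ST]{ST} P. Sarnak and J. Tsimerman, \emph{On Linnik and Selberg's conjecture about sums of Kloosterman sums}, in Algebra, Arithmetic, and Geometry, Vol. II, Progr. Math. 270, Birkh\"auser, 2009, 619--635.

\bibitem[S1]{S1} Q. Sun, \emph{Uniform bounds for Kloosterman sums of half-integral weight with applications}, arXiv:2305.19651.

\bibitem[S2]{S2} Q. Sun, \emph{Uniform bounds for Kloosterman sums of half-integral weight, same-sign case}, arXiv:2309.05233.

\bibitem[Ti]{Ti} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford Univ. Press, 1986.

\bibitem[Yo]{Yo} M. P. Young, \emph{Weyl-type hybrid subconvexity bounds for twisted $L$-functions and Heegner points on shrinking sets}, J. Eur. Math. Soc. 19 (2017), 1545--1576.

\end{thebibliography}

\end{document}
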